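# Partial regularity of area minimizing currents mod p without a center manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of the theorem of De Lellis, Hirsch, Marchese and Stuvard on the singular set of area minimizing currents mod $p$, and of the linear theorem behind it. The center manifold is replaced by one scalar function: the $L^2$ distance, in a ball, from the current to the family of smooth minimal surfaces. This function satisfies a three-ball inequality.

## 1. Results

Let $\Sigma\subset\mathbb R^L$ be a complete $C^{3,a}$ submanifold without boundary, of dimension $m+n$, with $0<a<1$. Let $\Omega$ be open and $p\ge2$.

**Theorem A.** *Let $T$ be an $m$-dimensional integer rectifiable current in $\Sigma$ that is area minimizing mod $p$ in $\Omega\cap\Sigma$. Its interior singular set has Hausdorff dimension at most $m-1$. If $p$ is odd, this set is countably $(m-1)$-rectifiable.*

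Here a point is regular if, near it, $T$ is congruent mod $p$ to a multiple of an embedded $C^1$ submanifold.

A *special $Q$-valued map* $u$ has at each point $Q$ values in $\mathbb R^n$ and a sign. The sign is forgotten where all values coincide (see §2). A point is regular for $u$ if, near it, $u$ has one sign and is a regular classical $Q$-valued map.

**Theorem B.** *Let $u$ be a Dir-minimizing special $Q$-valued map on a connected open subset of $\mathbb R^m$.*

1. *For some $\alpha(m,n,Q)>0$, the function $r^{2-m-2\alpha}\operatorname{Dir}(u,B_r(x))$ is nondecreasing. Hence $[u]_{\alpha,B_r}\le Cr^{1-m/2-\alpha}\operatorname{Dir}(u,B_{2r})^{1/2}$.*
2. *The set where all values coincide is the whole domain or has dimension at most $m-1$.*
3. *The singular set of $u$ has dimension at most $m-1$.*

### Previous proofs

Theorem A is Theorem 1.1 of [1]. That paper proves Theorem B. Its companion [2] deduces Theorem A by Almgren's program: higher integrability, strong approximation, center manifolds, normal approximation and intervals of flattening.

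The finer results of [9] build on that theory. Krummel and Wickramasekera [10] reduce the use of center manifolds for integral currents, but do not remove it. The preprints [11] give the bound $m-1$ for all stationary integral varifolds in Euclidean space, using a signed excess theorem and a center glued from local fits. Their statement covers neither $C^{3,a}$ ambient manifolds nor rectifiability. Lee [12], using [13], obtains the analogue of Theorem B for Dir-stationary maps by a considerably harder argument.

### What is new

The theorems are known. The proof has three new parts.

- Theorem B follows from two explicit competitors and an eigenvalue estimate, with no compactness argument (§2).
- The superlinear Lipschitz approximation follows from one comparison and hole filling, directly over a curved minimal surface (§4).
- A three-ball inequality and a scalar recursion replace the center manifold (§§5–6). There is no Whitney decomposition and no gluing.

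Several ideas are borrowed. Fitting by minimal surfaces, the subsolution property of the squared distance, and correcting a fit by the average of the sheets come from Brena, De Lellis and Franceschini [8]. The retraction and the case distinction in §2, and the graph formula in §4, come from [1]. The frequency is Almgren's, with weights as in work of Garofalo–Lin and Kukavica. We also adapt the Jerrard–Soner slice estimate, Lewis's use of Lipschitz truncation, Widman's hole filling and Borel's growth lemma.

### Tools

We use no result of [1], [2] or [8]–[13]. Besides $W^{2,q}$ and Schauder estimates, we use the following.

**(T1)** Slicing, the constancy theorem, the isoperimetric inequality and compactness for chains mod $p$ [5, 4.2.26]. As a standard consequence, limits of minimizers are minimizing and the mass measures converge.

**(T2)** For integral varifolds with bounded mean curvature: monotonicity and the Michael–Simon inequality [6]. The points with no flat tangent cone form a countably $(m-1)$-rectifiable set [7]. For the dimension bound alone, Almgren's stratification suffices here.

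**(T3)** The classical theory of $Q$-valued maps [3, Theorems 0.9, 0.11, 2.1, Corollary 2.2, Propositions 3.10, 3.22], [4]:

- $\mathcal A_Q(\mathbb R^n)$ has a positively homogeneous bi-Lipschitz embedding that preserves $|Du|$, onto a Lipschitz retract of a Euclidean space.
- Graphs of Lipschitz maps have no interior boundary.
- A minimizer on $B_1$ with trace $g$ has energy at most $c_0\operatorname{Dir}(g,\partial B_1)$, where $c_0<1/(m-2)$. For $m=2$ this means $c_0<\infty$.
- Minimizers are continuous, and their singular set has dimension at most $m-2$. On a connected domain, the set where all values coincide is everything or has dimension at most $m-2$.

We assume $m\ge2$. For $m=1$ the minimizers are, respectively, locally finite geodesic networks and constant-speed geodesics, and both theorems are elementary.

## 2. Proof of Theorem B

Let $\mathcal K$ be the image, under the embedding in (T3), of the $Q$-points with average zero. It is a closed cone and a Lipschitz retract. So is
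$$X_0=(\mathcal K\times\{0\})\cup(\{0\}\times\mathcal K),$$
by the retraction $(b,b')\mapsto\big((1-|b'|/|b|)_+b,\ (1-|b|/|b'|)_+b'\big)$.

The space of special $Q$-points is $X=X_0\times\mathbb R^n$, with norm $\sqrt Q|\cdot|$ on the last factor. The classical space is obtained by taking $X_0=\mathcal K$. Write $u=(v,\eta)$ and $v=(v^+,v^-)$. If $u_i$ are the values of $u$, then $\eta$ is their average and
$$|v|^2=\sum_i|u_i-\eta|^2,\qquad |Du|^2=\sum_i|Du_i|^2 .$$
For a minimizer, $\eta$ is harmonic and $v$ is minimizing. It suffices to study $v$.

**Part 1.** Let $g=(g^+,g^-):\partial B_1\to X_0$ have energy $1$. We extend it with energy at most a constant $c'<1/(m-2)$. Fix a small $\varepsilon>0$.

Suppose both sets $\{g^\pm=0\}$ have measure at least $\varepsilon$. Then $\int|g|^2\le C_\varepsilon$ by Poincaré's inequality. The extension $r^tg$ has energy at most $(1+C_\varepsilon t^2)/(m-2+2t)$, which suffices for small $t$.

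Otherwise we may assume $|\{g^-\ne0\}|<\varepsilon$. The Sobolev and Hölder inequalities give $\int|g^-|^2=o_\varepsilon(1)$. Use $(g^+,(2r-1)g^-)$ for $\frac12\le r\le1$, and the classical minimizer with trace $g^+$ inside. The energy is at most
$$\int_{1/2}^1r^{m-3}dr+2^{2-m}c_0+o_\varepsilon(1),$$
which suffices for small $\varepsilon$.

Thus $\operatorname{Dir}(v,B_r)\le c'r\frac d{dr}\operatorname{Dir}(v,B_r)$ for a.e. $r$. Integration and Morrey's lemma give Part 1.

**Part 2.** Fix $x$. Put $w=\frac12(r^2-|y-x|^2)_+$ and $R_x=(y-x)\cdot Dv(y)$, and define
$$H=\int_{B_r(x)}|v|^2,\qquad D=\int w|Dv|^2,\qquad I=D/H .$$
The variations $(1+tw)v$ and $v(y+tw(y-x))$, and the divergence theorem, give
$$D=\int_{B_r(x)}v\cdot R_x,\qquad rD'=mD+2\int_{B_r(x)}|R_x|^2,\qquad rH'=mH+2D .$$
Hence, where $H>0$,
$$rI'=\frac2H\int_{B_r(x)}|R_x-Iv|^2,\qquad r(\log H)'=m+2I. \tag{1}$$
So positivity of $H$ passes to smaller radii. By connectedness, either $v\equiv0$ or $H$ is always positive. Assume the latter. At zeros of $v$, Part 1 and (1) give $I\ge\alpha$.

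Fix $s>m-1$, $\Lambda>0$ and a small $\varepsilon$. The zeros with $I(x,0+)\le\Lambda$ form a countable union of bounded sets $Z$ with the following property: for some $I_0$ and $r_0$, we have $|I(x,r)-I_0|\le\varepsilon$ for all $x\in Z$ and $r\le5r_0$.

Let $x_0,x\in Z$ with $|x-x_0|<r\le r_0$. By (1), for some $t\in(2r,4r)$,
$$\int_{B_t(x)}|R_x-I_0v|^2\le C\varepsilon H(x_0,5r)\le C_\Lambda\varepsilon H(x_0,r).$$
The same holds with $x=x_0$. Subtracting,
$$\int_{B_r(x_0)}|(x-x_0)\cdot Dv|^2\le C_\Lambda\varepsilon H(x_0,r).$$
The quadratic form $\xi\mapsto\int_{B_r(x_0)}|\xi\cdot Dv|^2$ has trace at least $2\alpha H(x_0,r)/r^2$. Its top unit eigenvector $\xi_1$ therefore satisfies $|(x-x_0)\cdot\xi_1|\le\sigma r$, where $\sigma=C_\Lambda\sqrt\varepsilon$.

So $Z\cap B_r(x_0)$ is covered by $C\sigma^{1-m}$ balls of radius $\sigma r$ centered in $Z$. Choose $\varepsilon$ so that $C\sigma^{s+1-m}<1$ and iterate. This gives $\mathcal H^s(Z)=0$.

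**Part 3.** If $v\equiv0$, every point is regular. Otherwise, on the open sets $\{v^\pm\ne0\}$ the map $u$ is a classical minimizer. Apply (T3) there, and Part 2 to the rest. ∎

## 3. The distance to minimal surfaces

From now on chains, boundaries, masses and supports are taken mod $p$. Fix an integer $1\le Q\le p/2$. Let $X$ be the special target if $Q=p/2$, and the classical one otherwise. Let $\mathcal S_Q$ be the set of interior singular points of density $Q$, and fix $o\in\mathcal S_Q$.

After a dilation, monotonicity gives $r_*>0$ such that, for every *center* $z\in\mathcal S_Q\cap B_{r_*}(o)$ and every $r\le r_*$:

- $T$ is minimizing and has no boundary in $B_{4r}(z)$;
- $\|T\|(B_r(z))\le(Q+\frac12)\omega_mr^m$;
- $r^{-1}(\Sigma-z)\cap B_4$ is a graph over $T_z\Sigma$ with $C^{3,a}$ norm at most $r$.

A small constant $\varepsilon_0$ will be fixed in Lemma 5, and we take $r_*\ll\varepsilon_0$. Let $\mathcal M(z,r)$ be the class of nonempty $m$-dimensional $C^3$ minimal submanifolds $M$ of $\Sigma$ such that $M\cap B_r(z)$ is closed in $B_r(z)$, every chord of $M$ makes an angle at most $\pi/6$ with every tangent plane, and
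$$\kappa(M,r):=r+r\sup|A|+r^2\sup|\nabla A|\le\varepsilon_0 .$$
Here $A$ is the second fundamental form in $\mathbb R^L$. If $M$ passes close to $z$, then $M\cap B_r(z)$ is a graph with scaled $C^3$ norm at most $C\kappa$. The chord condition excludes a second sheet. Define
$$H(z,r)=\inf_{M\in\mathcal M(z,r)}\int_{B_r(z)}\operatorname{dist}^2(\cdot,M)\,d\|T\|,\qquad \mathcal E(z,r)=r^{-m-2}H(z,r).$$

We record three facts.

- $H$ is nondecreasing in $r$, because $\kappa(M,s)\le\frac sr\kappa(M,r)$ for $s\le r$.
- Every $m$-plane in $T_z\Sigma$ is, in the unit ball, $Cr$-close in $C^3$ to a rescaled member of $\mathcal M(z,r)$. This is the implicit function theorem for the Dirichlet problem, whose linearization is the Laplacian. In particular $\mathcal E\le C$.
- $H>0$. Otherwise, by Arzelà–Ascoli, $\operatorname{spt}T$ lies near $z$ in a $C^2$ $m$-manifold, and $z$ is regular by the constancy theorem.

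### Standing assumptions through §5

Rescale $B_r(z)$ to $B_1$. Fix $M$ in the class, and write $\kappa$ for $\kappa(M,r)$ and $d=\operatorname{dist}(\cdot,M)$. Assume
$$\int_{B_1}d^2\,d\|T\|\le E,\qquad\text{and put }\ell=E^\beta .$$
We write $f\lesssim g$ for $f\le C\ell^{-C}g$, and $f\approx g$ for $|f-g|\lesssim E^{1+\gamma}$.

The positive constants $C,c,\gamma$ may change from line to line. They depend only on $m,L,p,a$, and **not on $\beta$ or $\varepsilon_0$**. Only finitely many exponents occur, so we can fix $\beta>0$ so small that every factor $\ell^{-C}E^\gamma$ below is at most $\ell^3$. Then $E$ is taken small in terms of $\beta$ and $\varepsilon_0$.

By monotonicity, $d<\ell$ on $\operatorname{spt}T\cap B_{1-\ell}$, since otherwise $E\ge c\ell^{m+2}$. Let $\pi$ be the nearest point projection onto $M$, and put
$$x_0=\pi(0),\qquad U_s=M\cap B_s(x_0),\qquad \mathbf C_s=\Sigma\cap\pi^{-1}(U_s)\cap\{d<2\ell\}.$$
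Functions on $M$ are extended by composition with $\pi$. Integrals over $\mathbf C_s$ are with respect to $\|T\|$.

### Pointwise formulas

At $z\in\mathbf C_s$ put $x=\pi(z)$ and $\nu=z-x$. Let $P$ be the projection onto $T_xM$, and $S$ the projection onto an $m$-plane in $T_z\Sigma$. In integrals against $\|T\|$, $S$ is the tangent plane of $T$. Put
$$\mathcal B=P-PSP\ge0,\qquad \tau^2=\operatorname{tr}\mathcal B=\tfrac12|S-P|^2 .$$
Let $J$ be the Jacobian of $\pi$ on $S$, and $A_\nu$ the shape operator of $M$. With $h_S=\operatorname{tr}_SA_\Sigma$, stationarity in $\Sigma$ says that, for compactly supported $V$,
$$\int\mathcal DV\,d\|T\|=0,\qquad \mathcal DV:=\operatorname{div}_SV+h_S\cdot V .$$

**Lemma 1.** *We have*
$$\mathcal D\nu=\tau^2+O(\kappa d^2+d\tau^2), \tag{2}$$
$$1-J=\tfrac12\tau^2+O(\kappa d^2+\tau^4),\qquad 1-J\ge c\tau^2-Cd^2. \tag{3}$$
*If $Y$ is a $C^1$ tangent field on $M$ with $|Y|\le C$ and $\nabla Y=I+O(\kappa)$, then $\hat Y=(I-A_\nu)Y$ satisfies*
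$$\mathcal D\hat Y=\operatorname{div}_MY-\tau^2+O(\kappa d^2+\kappa\tau^2). \tag{4}$$

*Proof.* The chord $\nu$ differs from its projection $\nu'$ onto $T_x\Sigma$ by $O(\kappa d^2)$, and likewise at $z$. By minimality, the mean curvature vector of $M$ is $h_P$, which is normal to $\Sigma$. So $\operatorname{tr}A_\nu=h_P\cdot\nu$ and $h_S\cdot\nu$ are $O(\kappa d^2)$.

Since $D\pi=(I-A_\nu)^{-1}P$, we get (2) and $J=(1+O(\kappa d^2))\sqrt{\det(I-\mathcal B)}$. The latter gives (3).

For (4), write $\operatorname{div}_S\hat Y=\operatorname{tr}((S-P)D\hat Y)+\operatorname{tr}(PD\hat Y)$. At $x$, for tangent $b$ and normal $b'$,
$$D_b\hat Y=\nabla_bY+A(b,Y),\qquad D_{b'}\hat Y=-A_{b'}Y .$$
The off-diagonal part is antisymmetric, and $D\hat Y(z)=D\hat Y(x)+O(\kappa d)$. So the first trace is $-\tau^2+O(\kappa\tau^2+\kappa d\tau)$.

For the second trace, move $x$ with velocity $\tilde b=(I-A_\nu)^{-1}b$, keeping $\nu$ parallel in the normal bundle. Then $z$ has velocity $b$, and
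$$PD_b\hat Y=(I-A_\nu)\nabla_{\tilde b}Y-(\nabla_{\tilde b}A)_\nu Y .$$
By Codazzi's equation the trace is $\operatorname{div}_MY-D_Yh_P\cdot\nu+O(\kappa d^2)$. Since $h_P$ is normal to $\Sigma$,
$$-D_Yh_P\cdot\nu=h_P\cdot A_\Sigma(Y,\nu')+O(\kappa d^2).$$
Finally, the part of $\hat Y$ normal to $T_z\Sigma$ is $-A_\Sigma(Y,\nu')+O(\kappa d^2)$. Hence
$$h_S\cdot\hat Y=-h_P\cdot A_\Sigma(Y,\nu')+O(\kappa d^2+\kappa d\tau).$$
The two linear terms cancel. ∎

Since $S\nu$ is the gradient of $d^2/2$ along $T$, (2) gives $\Delta_Td^2\ge\tau^2-Cd^2$ weakly. Caccioppoli's inequality and Moser iteration yield
$$\sup_{\operatorname{spt}T\cap\mathbf C_{1-6\ell}}d^2+\int_{\mathbf C_{1-6\ell}}\tau^2\lesssim E,\qquad \int_{\mathbf C_{4/5}}\tau^2\le CE. \tag{5}$$

### Coordinates

Let $e_1,\dots,e_n$ be an orthonormal frame of the normal bundle of $M$ in $\Sigma$, obtained from constant vectors by projection and Gram–Schmidt. On $\mathbf C_s$ use the coordinates $(x,y)$, where $x$ is read in the graph chart of $M$ and $y_j=\nu\cdot e_j$. The derivative of $y$ along $S$ is $O(\tau+d)$.

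The inverse chart $\Psi(x,y)$ is the point of $\Sigma$ whose projection onto $x+T_x\Sigma$ is $x+\sum y_je_j$. It is a $C^{3,a}$ function of $y$ and of the $C^2$ data $(x,e_j(x),T_x\Sigma)$. Its derivatives of order at most three, with at most two in $x$, are within $C\kappa$ of those of an affine isometry.

Let $F(x,y,\xi)$ be the area integrand for graphs of slope $\xi$ in this chart. Let $DF$ denote its derivative in $(y,\xi)$. For small $(y,\xi)$ we obtain:

- **(F1)** $F=F(x,0,0)/J=F(x,0,0)+O(|y|^2+|\xi|^2)$, by (3). In particular $DF(x,0,0)=0$.
- **(F2)** $D^2F$ is $a$-Hölder in $(y,\xi)$, and is within $C(\kappa+|\xi|)$ of the Hessian of $\frac12|\xi|^2$.
- **(F3)** In $(y,\xi)$, the functions $F_{\xi\xi}$ and $F_{\xi y}$ are $C$-Lipschitz, and $F_{\xi x}$ is $C\kappa$-Lipschitz.

## 4. Lipschitz approximation

A Lipschitz map $u=(v,\eta)$ into $X$ has a graph $G_u$ in this chart, with no interior boundary. In the special case, put
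$$G_u=G_{\eta+v^+}-G_{\eta+v^-}+QG_\eta .$$
Modulo $2Q$ its slices are $\pm\sum_i[\![u_i]\!]$, with the sign of $u$. In both cases its mass is $\int\sum_iF(x,u_i,Du_i)\,dx$.

**Proposition 2.** *There are a Lipschitz map $u:U_{1-10\ell}\to X$ and a set $Z\subset U_{1-10\ell}$ such that $T=G_u$ and $\tau\le CE^\gamma$ over the complement of $Z$, and*
$$\operatorname{Lip}u\le CE^\gamma,\qquad \sup|u|^2+\int|Du|^2\lesssim E,\qquad |Z|+\|T\|(\pi^{-1}Z)\approx0 .$$

In particular $\int_{\mathbf C_{1-10\ell}}(d+\tau)^3\approx0$.

*Proof.* **Step 1: the number of sheets.** Let $T_x$ be the slice of $T$ by $\pi$, viewed as a $0$-chain in $\mathbb R^n$. Let $N(x)$ be its mass. By constancy, after orienting $M$, its total multiplicity is congruent to a fixed $k\in[0,p/2]$. Thus $N\ge k$.

Deform $T$ by $(x,y)\mapsto(x,\chi(x)y)$, where $\chi=0$ on $U_{1-7\ell}$, $\chi=1$ near $\partial U_{1-6\ell}$ and $|D\chi|\le C/\ell$. Over $U_{1-7\ell}$ the image is $k[\![M]\!]$. Elsewhere the Jacobian on $S$ is at most $J+C(\tau^2+d^2/\ell^2)$. This follows from (F1) when $\tau$ is small, and is trivial otherwise.

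Minimality, (3) and (5) give $\int_{U_{1-7\ell}}(N-k)\lesssim E$. So $\|T\|(\mathbf C_{1-7\ell})$ is close to $k\omega_m$. Monotonicity and the mass bound force $k=Q$. Therefore, for $s\le1-7\ell$,
$$\Phi(\lambda,s):=\int_{\mathbf C_s\cap\{\tau>\lambda\}}\tau^2+\int_{U_s}(N-Q)\lesssim E .$$

**Step 2: truncation.** Put $\gamma_0=1/(5m)$ and $b=\ell^2$. Let $\lambda\ge E^{\gamma_0}$ be small. On $U_{1-7\ell}$ define
$$\mu=\pi_\#\big((\tau+d)\|T\|\big)+(N-Q)\mathcal H^m .$$
Let $Z_\lambda$ be the set of $x\in U_{1-8\ell}$ such that some coordinate disc about $x$, of radius $t<b$, has $\mu$-measure greater than $\lambda t^m$. Let $K=U_{1-8\ell}\setminus Z_\lambda$.

On $K$ we have $\mu\le C\lambda\mathcal H^m$. Hence $T$ has no vertical part over $K$, and there $N=Q$ and $\tau\le C\lambda$ almost everywhere. For a.e. $x\in K$, the slice has mass $Q$ and total multiplicity $Q$ mod $p$. It is therefore a point $u(x)\in X$.

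We claim that $u$ is $C\lambda$-Lipschitz off a null set. Let $\mathcal F$ be the flat norm mod $p$. On almost every coordinate line, $T_{x'}-T_x$ bounds the $y$-projection of the one-dimensional slice of $T$ over $[x,x']$. Integrating over lines gives
$$|D_x\mathcal F(T_x-R_0)|\le C\mu$$
for every fixed $0$-chain $R_0$. Apply the maximal function inequality for BV functions, with $R_0$ in a countable dense set. This gives $\mathcal F(T_x-T_{x'})\le C\lambda|x-x'|$ for $x,x'\in K$ outside a null set with $|x-x'|<cb$. For more distant points the claim follows from the height bound (5).

To compare $\mathcal F$ with the metric of $X$, suppose $\mathcal F(T_x-T_{x'})<t<1$. Then $T_x-T_{x'}$ bounds a chain of mass less than $t$. Group the atoms of the two slices into clusters by joining those at distance at most $2t$. Slicing by the distance to a cluster shows that $T_x-T_{x'}$ has total multiplicity $0$ mod $p$ on it.

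If the slices have the same sign, each cluster contains equally many atoms of both. If they have opposite signs, then $p=2Q$ and there is only one cluster. In both cases $|u(x)-u(x')|\le Ct$, proving the claim.

Extend $u$ using the retraction onto $X$, with $\operatorname{Lip}u\le C\lambda$ and $\sup|u|^2\lesssim E$. Over $K$ we have $T=G_u$, since the slices agree and neither chain has a vertical part.

**Step 3: the size of $Z_\lambda$.** Fix a small $c_1>0$. By (5), $d\le c_1\lambda$ on the support. The region $\{\tau\le c_1\lambda\}$ contributes to the first term of $\mu$ a density at most $4c_1\lambda N\le4c_1\lambda Q+(N-Q)$. The weak $L^1$ maximal inequality therefore gives
$$\lambda^2|Z_\lambda\cap U_s|\le C\lambda\int_{\mathbf C_{s+2b}\cap\{\tau>c_1\lambda\}}\tau+C\lambda\int_{U_{s+2b}}(N-Q).$$
Split the first integral at $\tau=\Lambda\lambda$, where $1\le\Lambda\le1/\lambda$. With $C$ independent of $\Lambda$,
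$$\lambda^2|Z_\lambda\cap U_s|\le C\big[\Phi(c_1\lambda,s+2b)-(1-\Lambda^{-1})\Phi(\Lambda\lambda,s+2b)\big]. \tag{6}$$
Since $J\ge\frac12$ where $\tau\le\lambda$, we also get
$$|Z_\lambda\cap U_s|+\|T\|(\mathbf C_s\cap\pi^{-1}Z_\lambda)\le C\lambda^{-2}\Phi(c_1\lambda,s+2b)\lesssim\lambda^{-2}E. \tag{7}$$

**Step 4: comparison and hole filling.** Let $1-9\ell\le s\le1-8\ell-3b$. By (7), for some $s'\in(s,s+b)$ the boundary of $(T-G_u)\llcorner\mathbf C_{s'}$ has mass $\lesssim\lambda^{-2}E$. It has a filling in $\Sigma$ of mass
$$\lesssim(\lambda^{-2}E)^{m/(m-1)}\le E^{1+\gamma_0}.$$
Compare $T\llcorner\mathbf C_{s'}$ with $G_u\llcorner\mathbf C_{s'}$ plus this filling, and cancel the common part over $K$.

Over $Z'=Z_\lambda\cap U_{s'}$, the graph has mass at most $(Q+C\lambda^2)|Z'|$. By (3), $T$ has mass at least
$$\int_{Z'}N+\int_{\pi^{-1}Z'}(c\tau^2-Cd^2).$$
The $d^2$ term is $\lesssim\lambda^{-2}E^2$. For $\Lambda$ large, $\tau\le\Lambda\lambda$ over $K$. Hence
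$$\Phi(\Lambda\lambda,s)\le C\lambda^2|Z_\lambda\cap U_{s+b}|+C\ell^{-C}E^{1+\gamma_0}.$$
Insert (6), and call the resulting constant in front of the bracket $C_1$. Fix $\Lambda\ge2C_1$ and move the negative term to the left:
$$\Phi(\Lambda\lambda,s)\le\frac{C_1}{C_1+1/2}\,\Phi(c_1\lambda,s+3b)+C\ell^{-C}E^{1+\gamma_0}.$$

Iterate between the levels $E^{\gamma_0}$ and $E^{\gamma_0/2}$. The number of steps is comparable to $\log(1/E)$, so the total loss of radius is less than $\ell$. We obtain
$$\Phi(E^{\gamma_0/2},1-9\ell)\lesssim E^{1+3\gamma}$$
for some $\gamma\in(0,\gamma_0/3)$ independent of $\beta$.

Now take $\lambda=E^\gamma$ in Step 2 and in (7). The energy bound follows from (5), because $|Du_i|\le C(\tau+d)$ on the sheets over $K$. ∎

## 5. The three-ball inequality

Write $H_M(s)=\int_{B_s}d^2\,d\|T\|$.

**Proposition 3.** *Let $1-11\ell\ge s_1>s_2>s_3\ge e^{-3}$, with $s_2/s_1=s_3/s_2=e^{-\delta}$ and $\delta\le1$. Then*
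$$H_M(s_2)^2\le H_M(s_1)H_M(s_3)+C(\delta\kappa+\ell)E^2 .$$

*Proof.* On $M$ put
$$\rho=|x-x_0|,\qquad\theta=|\nabla\rho|^{-2},\qquad Y=\theta\rho\nabla\rho,\qquad w=\tfrac12(s^2-\rho^2)_+ .$$
We have $|\nabla\rho|^2=1-|(x-x_0)^\perp|^2/\rho^2$. For $j\le2$, the $j$-th derivative of $(x-x_0)^\perp$ is $O(\kappa\rho^{2-j})$. So $\|\theta-1\|_{W^{2,\infty}}\le C\kappa$ and $\nabla Y=I+O(\kappa)$. Also $Y\cdot\nabla\rho=\rho$, and $\theta\nabla w=-Y$ on $U_s$.

Write the sheets of $G_u$ as $x+\nu_i(x)$, and put $f=\sum|\nu_i|^2$. For a bounded tangent field $V$,
$$\int_{\mathbf C_s}V\cdot S\nu\approx\tfrac12\int_{U_s}V\cdot\nabla f. \tag{8}$$
Indeed, $V+D_V\nu_i$ is tangent to the sheet and equals $V+O(d+\tau)$. Its product with $S\nu_i$ is $\frac12\partial_V|\nu_i|^2$, and $|S\nu_i|\le d\tau$. The remaining errors are cubic or lie over $Z$.

For $e^{-3}\le s\le1-11\ell$ define
$$\mathsf H=\int_{U_s}f+\ell Es^m,\qquad \mathsf G=\tfrac12\int_{U_s}Y\cdot\nabla f,$$
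$$\mathsf D=\int_{\mathbf C_s}\theta w\tau^2,\qquad \mathsf W=\int_{\mathbf C_s}\mathcal B(Y,Y).$$
The added term in $\mathsf H$ ensures that $\int_{\mathbf C_s}d^2\le\mathsf H$, and that every quantity $\approx0$ is $O(\ell\mathsf H)$. Put $\kappa'=\kappa+\ell$, and let a dot denote $s\,d/ds$. We claim that, for a.e. $s$,
$$\dot{\mathsf H}=m\mathsf H+2\mathsf G+O(\kappa'\mathsf H),\qquad \mathsf G\le\sqrt{\mathsf W\mathsf H}+C\kappa'\mathsf H, \tag{9}$$
$$\mathsf D=\mathsf G+O(\kappa'\mathsf H),\qquad \dot{\mathsf D}=m\mathsf D+2\mathsf W+O(\kappa'(\mathsf D+\mathsf H)). \tag{10}$$

The first formula in (9) is the divergence theorem for $fY$. The second follows from (8), since $Y\cdot S\nu=-(I-S)Y\cdot\nu$ and $|(I-S)Y|^2=\mathcal B(Y,Y)$.

For the first formula in (10), test stationarity with $\theta w\nu$. By (2) and (8),
$$0=\mathsf D-\mathsf G+\tfrac12\int_Mw\nabla\theta\cdot\nabla f+O(\kappa'\mathsf H).$$
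The integral is $O(\kappa\mathsf H)$ after integration by parts.

For the second, test with $\theta w\hat Y$. By (4) and the formula for $D\pi$,
$$0=\int_{\mathbf C_s}\operatorname{div}_M(\theta wY)-\mathsf D+\mathsf W+O(\kappa'(\mathsf D+\mathsf H)).$$
Insert $1=J+(1-J)$ in the integral. The first part is $\int_{U_s}(N-Q)\operatorname{div}_M(\theta wY)\approx0$. For the other part use (3) and
$$\operatorname{div}_M(\theta wY)=(m+2+O(\kappa))\theta w-\theta s^2\quad\text{on }U_s .$$
That part equals $\frac12(m+2)\mathsf D-\frac12\dot{\mathsf D}$, up to the allowed error. This proves (10).

Put $I=\mathsf D/\mathsf H$. From (9) and (10), $\mathsf W/\mathsf H\ge I^2-C\kappa'I$, and hence
$$\dot I\ge-C\kappa'(1+I),\qquad \dot{\mathsf H}/\mathsf H=m+2I+O(\kappa').$$
Thus $I(e^{-\delta}s)\le I(s)+C\delta\kappa'(1+I(s))$. Integrating, the numbers $L_j=\log(\mathsf H(s_j)/\mathsf H(s_{j+1}))\ge0$ satisfy
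$$L_2\le L_1+C\delta\kappa'(1+L_1).$$
Since $(1+L_1)e^{-L_1}\le1$, it follows that $e^{-L_2}\ge e^{-L_1}-C\delta\kappa'$.

Multiply by $\mathsf H(s_1)\mathsf H(s_2)$. It remains to note that $\mathsf H=H_M+O(\ell E)$. Indeed, on the support, $B_s$ and $\mathbf C_s$ differ only over a layer of width $\lesssim E^{1/2}$, where $d^2\lesssim E$. ∎

Next we find one minimal surface that is almost optimal in all smaller balls at once. Write $u=(v,\eta)$ for the map of Proposition 2.

**Proposition 4.** *There is $M'\in\mathcal M(0,1-15\ell)$, whose value of $\kappa$ at each rescaled radius $s\le1$ is at most $s(\kappa+\ell^2)$, with the following property. For every center $z$ and every ball $B=B_s(z)\subset B_{1-15\ell}$ with $s\ge\ell$,*
$$H(z,s)\approx\int_B\operatorname{dist}^2(\cdot,M')\,d\|T\|\approx\int_{M\cap B}|v|^2. \tag{11}$$

*Proof.* **The average is almost minimal.** Put $\mathcal L(\psi)\zeta=\int DF(x,\psi,D\psi)\cdot(\zeta,D\zeta)\,dx$. By (F1) and (F2),
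$$\sum_iDF(x,u_i,Du_i)=Q\,DF(x,\eta,D\eta)+O\big((|u|+|Du|)^{1+a}\big).$$
Stationarity under $(x,y)\mapsto(x,y+t\zeta(x))$ and Proposition 2 give, for compactly supported Lipschitz $\zeta$,
$$|\mathcal L(\eta)\zeta|\lesssim E^{1/2+\gamma}\|\zeta\|_{W^{1,2}}+E^{1+\gamma}\|\zeta\|_{W^{1,\infty}}. \tag{12}$$

**Construction of $M'$.** Mollify $\eta$ at scale $t=E^{1/8}$. The result $\eta_t$ has $C^2$ norm $\lesssim E^{1/4}$. By averaging, choose $U=U_{s'}$ with $s'\in(1-12\ell,1-11\ell)$ such that $\eta$ has energy $\lesssim tE$ within distance $4t$ of $\partial U$.

Interpolate between $\eta$ and $\eta_t$ in a layer of width $t$. This gives $\tilde\eta$, equal to $\eta_t$ on $\partial U$, with
$$\operatorname{Lip}\tilde\eta\le CE^\gamma,\qquad\|\tilde\eta-\eta\|^2_{W^{1,2}(U)}\lesssim tE .$$

By (F1)–(F3), the equation $\mathcal L(\psi)=0$ has the form $\Delta\psi=\mathcal R(\psi)$. Here $\mathcal R(0)=0$, and $\mathcal R:W^{2,2m}(U)\to L^{2m}(U)$ has small Lipschitz constant near $0$. The domain $U$ is $C^2$-close to a ball. The contraction principle gives a solution with $\psi=\eta_t$ on $\partial U$ and $\|\psi\|_{W^{2,2m}}\lesssim E^{1/4}$.

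Put $\zeta=\tilde\eta-\psi$. By (F2) and Poincaré's inequality,
$$c\|\zeta\|_{W^{1,2}}^2\le\mathcal L(\tilde\eta)\zeta\le\mathcal L(\eta)\zeta+C\|\tilde\eta-\eta\|_{W^{1,2}}\|\zeta\|_{W^{1,2}}.$$
With (12), this yields $\int_U|\eta-\psi|^2\approx0$.

Let $M'$ be the graph of $\psi$ over $U_{1-13\ell}$. As graphs over a fixed plane, $M$ and $M'$ solve the minimal surface system of $\Sigma$, whose coefficients are $C^{1,a}$. Interior Schauder estimates bound their $C^{3,a}$ norms on this region by $C\ell^{-C}$. They differ by $\lesssim E^{1/4}$ uniformly, hence by $\lesssim E^\gamma$ in $C^3$, by interpolation. This gives the bound on $\kappa$. Since $(1-15\ell)(\varepsilon_0+\ell^2)\le\varepsilon_0$ and $M'$ has small slope, $M'$ belongs to the class.

**Upper bound.** We have $\sum_i|u_i-\psi|^2=|v|^2+Q|\eta-\psi|^2$. The set $Z$ and a layer of width $\lesssim E^{1/2}$ around $\partial B$ contribute $\approx0$. So the middle term of (11) is at most the last, up to an error $\approx0$. It is also at least $H(z,s)$.

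**Lower bound.** Since $H(z,s)\le E$, it suffices to consider $M''\in\mathcal M(z,s)$ with $\int_B\operatorname{dist}^2(\cdot,M'')\,d\|T\|\le2E$. Now put $t=E^{1/(4m+8)}$.

Every $x\in M\cap B_{s-t}(z)$ is within $t^2$ of $M''$. Otherwise, since $N\ge1$, the part of $T$ over $M\cap B_{t^2/4}(x)$ would contribute at least $ct^{2m+4}=cE^{1/2}$.

Both surfaces have curvature $\lesssim1$. So at $x\in M\cap B_{s-3t}(z)$, the plane $T_xM$ differs by $\lesssim t$ from the nearby tangent planes of $M''$. Let $\nu''$ be the displacement from the nearest point of $M''$. On $B_{t^2}(x)$ it follows that $|D\nu''-(I-P)|\lesssim t$. For the points $z_i=\Psi(x,u_i(x))$ we obtain
$$\sum_i|\nu''(z_i)|^2\ge\frac1{2Q}\sum_{i,j}|\nu''(z_i)-\nu''(z_j)|^2\ge(1-C\ell^{-C}t)|v(x)|^2 .$$
Integrate over $x\notin Z$. The omitted layer and $Z$ contribute $\approx0$ to $\int|v|^2$. This proves (11). ∎

Apply Proposition 3 to $M'$ in $B_{1-15\ell}$, rescaled, with $2E$ in place of $E$. Then use (11). Writing $H(s)=H(0,s)$, we obtain
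$$\boxed{H(e^{-2\delta})^2\le H(e^{-\delta})H(e^{-3\delta})+C(\delta\kappa+\ell)E^2}\qquad(80\ell\le\delta\le1). \tag{13}$$

## 6. Iteration and doubling

We return to the original scale. Put $c_*=e^{-2m-7}$.

**Lemma 5.** *For suitable $\varepsilon_0,\varepsilon_1>0$ the following holds. Let $z$ be a center, $0<\delta\le1$ and $t_j=e^{-j\delta}t_0\le r_*$. Put $H_j=H(z,t_j)$, $\mathcal E_j=\mathcal E(z,t_j)$ and $q_j=H_{j+1}/H_j$. If*
$$H_2\ge c_*H_0,\qquad\sum_{j=0}^{j_*}\mathcal E_j^\beta\le\varepsilon_1\delta,$$
*then $q_j\ge q_1/2\ge c_*/2$ for $1\le j\le j_*+2$.*

*Proof.* We have $q_0,q_1\ge c_*$. We construct $M_j\in\mathcal M(z,t_j)$ whose integral in the definition of $H_j$ is at most $2H_j$. Start with any such $M_0$. Put $\kappa_j=\kappa(M_j,t_j)$ and $\ell_j=(2\mathcal E_j)^\beta$.

Suppose $j\le j_*$, $M_j$ is given, and $q_j,q_{j+1}\ge c_*/2$. Apply §5 with $E=2\mathcal E_j$, and let $M_{j+1}=M'$. By (11), its integral on $B_{t_{j+1}}(z)$ is at most $H_{j+1}+\ell_jH_j\le2H_{j+1}$. Proposition 4 and (13) give
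$$\kappa_{j+1}\le e^{-\delta}\kappa_j+\ell_j,\qquad q_{j+2}\ge q_{j+1}-C(\delta\kappa_j+\ell_j).$$
The first recursion gives $\delta\sum_{i\le j}\kappa_i\le C(\varepsilon_0+\varepsilon_1)$. The second then gives $q_{j+2}\ge q_1-C(\varepsilon_0+\varepsilon_1)$. Choose $\varepsilon_0$, and then $\varepsilon_1$, so small that §5 applies and this loss is at most $c_*/2$. The induction closes. ∎

**Lemma 6.** *Let $z_k\to o$ be centers and $s_k\to0$. A subsequence of the rescalings of $T$ at $(z_k,s_k)$ converges to a minimizing cone of density $Q$. If the cone is flat, then $\mathcal E(z_k,s_k)\to0$. Otherwise there is $c>0$ such that*
$$\liminf_k\mathcal E(z_k,\lambda s_k)\ge c\quad\text{for every }\lambda>0 .$$

*Proof.* The points $z_k$ and $o$ have density $Q$. By monotonicity, all mass ratios of the limit about the origin equal $Q$, so it is a cone. In the flat case, use the minimal surfaces close to its plane from §3.

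If no such $c$ exists, take a diagonal sequence and use the scale invariance of the cone. By Arzelà–Ascoli, its support lies near the vertex in a $C^2$ $m$-manifold. It is then flat. ∎

From here on, constants may also depend on $T$ and on the sequence considered.

**Lemma 7.** *If $r_k\to0$ and $\mathcal E(o,r_k)\to0$, then*
$$\liminf_k H(o,e^{-2}r_k)/H(o,r_k)>0 .$$

*Proof.* We omit $o$ from the notation.

**Case 1: $\mathcal E(r)\le Cr$ for all $r\le r_*$.** Put $\delta(r)=H(r)^{\beta/(3m+12)}$. There are arbitrarily small $t_0$ with
$$H(e^{-2\delta(t_0)}t_0)\ge c_*H(t_0).$$
Otherwise, iterating $r\mapsto e^{-2\delta(r)}r$ would make $H$, and hence $\delta$, decrease geometrically. The radii would converge to a positive radius at which $H=0$, which is impossible.

Take such a $t_0$ and $\delta=\delta(t_0)$. In the notation of Lemma 5,
$$\mathcal E_j^{m+4}\le(Ct_j)^{m+3}t_j^{-m-2}H_j\le Ct_jH_0 .$$
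Hence $\sum_j\mathcal E_j^\beta\le C\delta^{-1}H_0^{\beta/(m+4)}=C\delta^2$. This is at most $\varepsilon_1\delta$ if $t_0$ is small. Lemma 5 gives $q_j\ge c_*/2$ for all $j$. Since $\delta$ is now fixed, the claim follows.

**Case 2: $\mathcal E(r)/r$ is unbounded.** Choose $s_k\in[r_k,r_*]$ such that
$$\mathcal E(r)\le2\,\frac r{s_k}\,\mathcal E(s_k)\qquad\text{for }r_k\le r\le r_*. \tag{14}$$
Then $s_k\to0$, because $\mathcal E$ is bounded.

We claim that $\mathcal E(s_k)\to0$. Otherwise the nonflat alternative of Lemma 6 holds along a subsequence. Since $H$ is monotone and $\mathcal E(r_k)\to0$, this forces $r_k/s_k\to0$. Then (14) gives $c\le C\lambda$ for every $\lambda>0$, a contradiction.

Apply Lemma 5 with $\delta=1$, $t_0=e^2s_k$, and $j_*$ the last index with $t_{j_*}\ge r_k$. By (14),
$$H_0\le2e^{2m+6}H_2,\qquad\sum_{j\le j_*}\mathcal E_j^\beta\le C\mathcal E(s_k)^\beta\to0 .$$
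Thus $H(e^{-2}r_k)\ge H_{j_*+3}\ge(c_*/2)^3H(r_k)$ for large $k$. ∎

## 7. Proof of Theorem A

A flat tangent cone has constant integer multiplicity at most $p/2$. By (T2), it suffices to prove
$$\dim\mathcal S_Q\le m_Q:=\begin{cases}m-1,&Q=p/2,\\ m-2,&Q<p/2.\end{cases}$$
Indeed, for odd $p$ every $\mathcal S_Q$ with $Q\le p/2$ is then $\mathcal H^{m-1}$-null.

Suppose $\mathcal H^\sigma(\mathcal S_Q)>0$ for some $\sigma>m_Q$. The density theorem for Hausdorff content [5, 2.10.19] gives $o\in\mathcal S_Q$ and $r_k\to0$ with
$$\mathcal H^\sigma_\infty(\mathcal S_Q\cap B_{r_k/4}(o))\ge cr_k^\sigma .$$
Rescale at $(o,r_k)$ and pass to a subsequence. The currents converge to a cone. The closures of these sets converge to a compact set $\Gamma\subset\overline B_{1/4}$, with $\mathcal H^\sigma_\infty(\Gamma)>0$.

**Step 1: the cone is flat.** By upper semicontinuity, the cone has density at least $Q$ on $\Gamma$. It is therefore invariant along the span of $\Gamma$. If it is not flat, this span has dimension at most $m-1$. Since $\sigma>m_Q$, the only possibility is $Q<p/2$ with dimension exactly $m-1$.

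The cone is then a sum of $2Q$ oriented half-planes with a common edge, counted with multiplicity. Their boundaries cancel mod $p$, and $2Q<p$, so both boundary orientations occur. Any two half-planes with opposite boundary orientations form a minimizing cycle, hence a plane. So all the half-planes lie in one plane.

The cone is therefore flat, and $E_k:=2\mathcal E(o,r_k)\to0$.

**Step 2: a nonzero limit.** In the rescaled picture, choose $M_k$ in the class with $\int_{B_1}\operatorname{dist}^2(\cdot,M_k)\,d\|T\|\le E_k$. These surfaces converge to the plane of the cone, locally in $C^3$ by Schauder estimates. Identify that plane with $\mathbb R^m$.

Let $u_k$ be given by Proposition 2. By (5) and the bound on $Z$, the maps $\hat u_k=E_k^{-1/2}u_k$ are bounded in $W^{1,2}(B_{3/4})$. A subsequence converges weakly, and strongly in $L^2$, to a map $u=(v,\eta)$ into $X$.

If $z_k$ are centers with $(z_k-o)/r_k\to z\in\overline B_{1/4}$, then (11) gives
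$$\frac{H(z_k,sr_k)}{2H(o,r_k)}\longrightarrow\int_{B_s(z)}|v|^2\qquad(0<s\le\tfrac14). \tag{15}$$
By Lemma 7, $v\not\equiv0$ on $B_{1/4}$.

**Step 3: the limit is minimizing in $B_{1/2}$.** Let $g\in W^{1,2}(B_{3/4},X)$ equal $u$ outside $B_{1/2}$. Let $\varrho$ be the retraction onto $X$. Lipschitz truncation followed by $\varrho$ gives a Lipschitz map $g_\varepsilon$ into $X$, within $\varepsilon$ of $g$ in $W^{1,2}$.

For small $t$, choose an annulus $B_{s+t}\setminus B_s\subset B_{3/4}\setminus B_{1/2}$ on which a subsequence of the $\hat u_k$, and hence $u$, has energy at most $Ct$. Let $\chi$ be a cutoff equal to $1$ on $B_s$ and $0$ outside $B_{s+t}$, with $|D\chi|\le C/t$. Put
$$g_k=\varrho\big(\chi g_\varepsilon+(1-\chi)\hat u_k\big).$$
Its energy on the annulus is at most $C(t+\varepsilon^2/t^2)+o(1)$. The maps $E_k^{1/2}g_k$ tend to $0$ in $W^{1,\infty}$.

Add the cycle $G_{E_k^{1/2}g_k}-G_{u_k}$ to the rescaled current. By minimality and Proposition 2, the mass of $G_{u_k}$ exceeds that of the new graph by at most $o(E_k)$. Since $M_k$ and the rescaled $\Sigma$ become flat, (F1) and (F2) give, on both graphs,
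$$F=F(x,0,0)+\tfrac12|\xi|^2+o(1)(|y|^2+|\xi|^2).$$
Divide by $E_k$ and pass to the limit:
$$\operatorname{Dir}(u,B_s)\le\operatorname{Dir}(g_\varepsilon,B_s)+C(t+\varepsilon^2/t^2).$$
Let $\varepsilon\to0$, cancel the common energy outside $B_{1/2}$, and let $t\to0$. So $u$ is minimizing.

By Theorem B, or by (T3) if $Q<p/2$, the map $v$ is continuous in $B_{1/2}$ and its zero set has dimension at most $m_Q$.

**Step 4: $v$ vanishes on $\Gamma$.** Suppose $z\in\Gamma$ and $v(z)\ne0$. Choose centers $z_k$ as in (15). We apply Lemma 5 at $z_k$, with $\delta=1$ and $t_0=sr_k$.

By (15) and continuity, we can fix $s$ so small that $q_0,q_1\ge0.9\,e^{-m}$ for large $k$. In particular $H_2\ge c_*H_0$. Also $\mathcal E_j\to0$ as $k\to\infty$, for each fixed $j$. As long as $\sum_{j\le j_*}\mathcal E_j^\beta\le\varepsilon_1$, Lemma 5 gives
$$\mathcal E_{j+1}=e^{m+2}q_j\mathcal E_j\ge3\mathcal E_j\qquad(1\le j\le j_*+2).$$
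So there is a first index $j_k$ at which the sum exceeds $\varepsilon_1$, and $j_k\to\infty$. The geometric growth up to that index implies
$$\mathcal E_{j_k}\ge c>0,\qquad\mathcal E_{j_k-i}\le C3^{-i}\quad(0\le i<j_k).$$
Apply Lemma 6 at $(z_k,t_{j_k})$. The first inequality excludes the flat alternative, and the second excludes the nonflat one. This contradiction shows that $v(z)=0$.

Thus $\Gamma$ lies in a set of dimension at most $m_Q<\sigma$, although $\mathcal H^\sigma_\infty(\Gamma)>0$. This contradiction proves Theorem A. ∎
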